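\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tight}{\trianglelefteq}

\begin{document}

\title[Recurrence for overlapping self-conformal sets]{Quantitative recurrence for overlapping self-conformal sets without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a zero--full law for the Lebesgue measure of recurrence sets in self-conformal subsets of the line, in the regime where overlaps are unavoidable. The law holds for almost every member of every non-degenerate analytic family, simultaneously for all rates whose volume sum has monotone terms. Neither separation nor transversality is assumed. The same law holds for shrinking targets, which proves the monotone case of Baker's conjecture on approximation by $\beta$-expansions. We also show that in every such family, an ergodic measure whose entropy exceeds its Lyapunov exponent projects to an absolutely continuous measure for almost every parameter. Transversality is replaced by a bound for tangencies between smooth graphs, of which we give a self-contained proof.
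\end{abstract}

\maketitle

\section{Introduction}

Poincar\'e's theorem says that a typical orbit returns arbitrarily close to its starting point. Quantitative recurrence asks how fast this happens. General bounds were found by Boshernitzan \cite{Bos} and by Barreira and Saussol \cite{BarSau}. For a particular system one hopes for more, namely an analogue of Khintchine's theorem in which a single series decides whether a given rate is achieved. Extending work of Chang, Wu and Wu \cite{CWW}, Baker and Farmer obtained such a law for self-conformal sets.

\begin{theorem}[\cite{BF}]\label{BF theorem}
Let $X$ be the attractor of a $C^{1+\alpha}$ conformal iterated function system with the open set condition. Let $\gamma$ be its dimension, let $T:X\to X$ be induced by the shift, and let $\varphi:\N\to(0,\infty)$. The set of $x\in X$ with $|T^nx-x|<\varphi(n)$ for infinitely many $n$ has zero or full $\mathcal H^\gamma$-measure according as $\sum\varphi(n)^\gamma$ converges or diverges.
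\end{theorem}

There are now versions of this theorem for many other maps and measures. See \cite{HLV,HLSW,PS} and the survey \cite{HeLV}.

This paper concerns systems that overlap. If the zero $\gamma$ of the pressure exceeds the dimension of the ambient space, then $\mathcal H^\gamma(X)=0$ and the relevant measure is Lebesgue measure. A point may have many orbits, one for each of its codings, and some of them can recur exponentially fast. The problem is to find the exact rate. Its difficulty is that the periodic points of period $n$ must be understood at a scale exponentially smaller than the cylinders of level $n$.

Baker and Koivusalo \cite{BK} studied this problem for affine systems with typical translations, building on Baker's work on the corresponding approximation problem \cite{BakMem}. The model case of the latter is that of $\beta$-expansions. Baker \cite{Bak1} conjectured that almost every $\beta\in(1,2)$ has the following property: whenever $\sum h(n)=\infty$, almost every $x\in[0,1/(\beta-1)]$ satisfies
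\begin{equation}\label{beta}
0\le x-\sum_{i=1}^n\omega_i\beta^{-i}\le \frac{h(n)}{2^n}
\end{equation}
for infinitely many words $\omega_1\cdots\omega_n$ over $\{0,1\}$. He proved that Garsia numbers have this property.

The results for general families in \cite{BakMem,BK} have two limitations. First, they need transversality, which for \eqref{beta} restricts $\beta$ to $(1.497\ldots,2)$. Second, they need more than divergence of the volume sum: the sum must diverge along every set of upper density close to one. This admits $h(n)=1/n$ but not $h(n)=1/(n\log n)$. On the line, and for monotone $h$, we remove both limitations.

\subsection{Statement of results}
Let $\D$ be a finite set with at least two elements, $Y\subset\R$ a compact interval, and $\Lambda\subset\R$ an open interval. An \emph{analytic family} $(\Phi_t)_{t\in\Lambda}$ consists of maps $\phi_{i,t}:Y\to Y$, $i\in\D$, such that $(t,x)\mapsto\phi_{i,t}(x)$ is real analytic on a neighbourhood of $\Lambda\times Y$ and $0<|\phi_{i,t}'|<1$ on $Y$. For a word $I=i_1\cdots i_n$ put $|I|=n$, $\phi_{I,t}=\phi_{i_1,t}\circ\cdots\circ\phi_{i_n,t}$ and $\|\phi_{I,t}'\|=\sup_Y|\phi_{I,t}'|$. The coding map and the attractor are
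\[
\pi_t(\omega)=\lim_{n\to\infty}\phi_{\omega_1\cdots\omega_n,t}(y)\quad(y\in Y),\qquad X_t=\pi_t(\D^\N).
\]
As in Hochman's work \cite{Hoc}, we call the family \emph{non-degenerate} if distinct sequences $\omega$ give distinct functions $t\mapsto\pi_t(\omega)$. This holds as soon as the first level cylinders are disjoint for one parameter in $\Lambda$. Let
\[
P(t)=\lim_{n\to\infty}\frac1n\log\sum_{I\in\D^n}\|\phi_{I,t}'\|.
\]
The condition $P(t)>0$ is equivalent to $\gamma>1$.

Write $\sigma$ for the shift on $\D^\N$ and $\Leb$ for Lebesgue measure. Given $\varphi:\N\to(0,\infty)$ and $\zeta\in\D^\N$, the recurrence set and the shrinking target set are
\begin{align*}
R_t(\varphi)&=\{\pi_t(\omega):|\pi_t(\sigma^n\omega)-\pi_t(\omega)|<\varphi(n)\text{ for infinitely many }n\},\\
W_t(\zeta,\varphi)&=\{\pi_t(\omega):|\pi_t(\sigma^n\omega)-\pi_t(\zeta)|<\varphi(n)\text{ for infinitely many }n\}.
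\end{align*}
When codings are unique, $R_t(\varphi)$ is the set in Theorem \ref{BF theorem}. Our main result is the following.

\begin{theorem}\label{Main}
Let $(\Phi_t)$ be a non-degenerate analytic family and let $\zeta\in\D^\N$. For almost every $t$ with $P(t)>0$ we have $\Leb(X_t)>0$, and the following hold for every $\varphi:\N\to(0,\infty)$.
\begin{enumerate}
\item If $\sum_{n}e^{nP(t)}\varphi(n)<\infty$, then $\Leb(R_t(\varphi))=\Leb(W_t(\zeta,\varphi))=0$.
\item If $e^{nP(t)}\varphi(n)$ is non-increasing and $\sum_{n}e^{nP(t)}\varphi(n)=\infty$, then
\[
\Leb(R_t(\varphi))=\Leb(W_t(\zeta,\varphi))=\Leb(X_t).
\]
\end{enumerate}
\end{theorem}

The exceptional set of parameters does not depend on $\varphi$. Taking the family $\{tx,\,tx+1-t\}$ with $t=1/\beta$ and $\zeta=0^\infty$ gives the monotone case of Baker's conjecture.

\begin{corollary}
For almost every $\beta\in(1,2)$ the following holds. If $h:\N\to(0,\infty)$ is non-increasing and $\sum h(n)=\infty$, then almost every $x\in[0,1/(\beta-1)]$ has a $\beta$-expansion $(\omega_i)$ that satisfies \eqref{beta} for infinitely many $n$.
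\end{corollary}

Some parameters must be excluded. If $\beta$ is the golden ratio, the sums in \eqref{beta} take only $O(\beta^n)$ values, and the conclusion fails for $h\equiv1$. We do not settle the conjecture for non-monotone $h$.

On the way to Theorem \ref{Main} we prove a result of independent interest. For a shift-invariant measure $m$, let $\operatorname{ent}(m)$ be its entropy and let $\chi_t(m)=-\int\log|\phi_{\omega_1,t}'(\pi_t\sigma\omega)|\,dm(\omega)$ be its Lyapunov exponent.

\begin{theorem}\label{AC}
Let $(\Phi_t)$ be a non-degenerate analytic family and let $m$ be an ergodic shift-invariant probability measure on $\D^\N$. For almost every $t$ with $\operatorname{ent}(m)>\chi_t(m)$, the measure $\pi_tm$ is absolutely continuous.
\end{theorem}

Under transversality this goes back to Solomyak \cite{Sol}; see \cite{BSSS,SSU} for conformal systems. Without transversality, Hochman \cite{Hoc} found the typical dimension in non-degenerate self-similar families. Absolute continuity was then proved for several classes of self-similar measures by using their convolution structure \cite{KO,SSS,Shm}. Theorem \ref{AC} needs no such structure in either the maps or the measure.

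Transversality asks that two graphs $t\mapsto\pi_t(\omega)$ with different first digits are never tangent. We show instead that tangencies are rare. Put $|f|_{k,t}=\max_{0\le j\le k}|f^{(j)}(t)|$.

\begin{theorem}\label{Tangency}
Let $k\ge1$ and $s>1$, and let $\mathcal F\subset C^\infty([0,1])$ satisfy $\sup_{f\in\mathcal F}\|f^{(j)}\|_\infty<\infty$ for each $j\geq 0$. There is $c\in(0,1/3)$ such that the following holds for all small $\delta>0$. Let $Q\subset[0,1]$ be an interval with $|Q|\ge\delta^c$, and let $w$ be a finitely supported measure on $\mathcal F$ of mass at most one. Suppose that for all $f$ in its support, all $t\in Q$ and all $\rho>0$,
\[
w\{f\}\le\delta^{1-c},\qquad w\{g\ne f:|g-f|_{k,t}\le\rho\}\le\delta^{-c}\rho^s.
\]
Then, for $(f,t)\in\mathcal F\times Q$ outside a set of $w\times\Leb$-measure at most $\delta^c|Q|$,
\begin{equation}\label{few tangencies}
w\{g\ne f:|g(t)-f(t)|\le\delta,\ |g'(t)-f'(t)|\le\delta^{1/4}\}\le\delta^{1+c}.
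\end{equation}
\end{theorem}

The closest earlier results are Zahl's tangency and maximal estimates \cite{Zahl}, which extend Wolff's work on circles \cite{Wol}, and the restricted projection theorem of Gan, Guo and Wang \cite{GGW}. Proposition \ref{Boxes} below is a multiscale form of the latter for the moment curve. Our proof uses neither decoupling nor polynomial partitioning. It combines the planar transversality argument with submodularity of entropy, which B\'enard and He \cite{BH} also use to handle boxes with unequal sides, and with a comparison argument from the theory of viscosity solutions \cite{CL}.

\medskip
\noindent\textbf{Notation.} We write $f\preceq g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\preceq g\preceq f$. The set of sequences beginning with $I$ is $[I]$, and $X_{I,t}=\pi_t[I]$. The longest common prefix of $\omega$ and $\omega'$ is $\omega\wedge\omega'$. For a set $S$ of words, $m(S)$ means $\sum_{I\in S}m[I]$. Balls are open, and $\|\cdot\|_1$ denotes both the $L^1$ norm and total variation.

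\section{Proofs of Theorems \ref{Main} and \ref{AC}}

In this section we assume Theorem \ref{Tangency}. It suffices to work on a compact interval of parameters, which we identify with $[0,1]$. We begin with some standard properties, all uniform in $t$.

\begin{itemize}
\item There are $0<\lambda_1<\lambda_2<1$ with $\lambda_1^{|I|}\le\|\phi_{I,t}'\|\le\lambda_2^{|I|}$. Moreover $|\phi_{I,t}'(x)|\asymp\|\phi_{I,t}'\|$ on $Y$.
\item For $t$ in a thin complex neighbourhood of $[0,1]$, the maps $\phi_{i,t}$ contract a fixed complex neighbourhood of $Y$ into itself. Hence the functions $f_\omega(t)=\pi_t(\omega)$ are holomorphic and uniformly bounded there, and they depend H\"older continuously on $\omega$. By Cauchy's estimates, Theorem \ref{Tangency} applies to $\mathcal F=\{f_\omega\}$.
\item The Gibbs measure $m_t$ of $u_t(\omega)=\log|\phi_{\omega_1,t}'(\pi_t\sigma\omega)|$ satisfies
\begin{align}
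m_t[I]&\asymp\|\phi_{I,t}'\|e^{-|I|P(t)},\label{Gibbs}\\
m_t[I]&\le e^{C|I||t-t'|}m_{t'}[I].\label{Lipschitz}
\end{align}
\end{itemize}
For \eqref{Gibbs} see \cite{PP}. To check \eqref{Lipschitz}, recall from \cite[Chapter 4]{PP} that the leading eigenvalue $e^{P(t)}$, eigenfunction $v_t$ and eigenfunctional $\ell_t$ of the transfer operator on a H\"older space are analytic in $t$. For $|I|=n\ge1$ we have $m_t[I]=\ell_t(F_t)$, where
\[
F_t(\omega)=v_t(I\omega)\exp\Big(\sum_{j<n}u_t(\sigma^jI\omega)-nP(t)\Big).
\]
The H\"older norm of $F_t$ is $\preceq\min F_t$, and $|\partial_tF_t|\preceq nF_t$. Thus $|\partial_tm_t[I]|\preceq n\,m_t[I]$.

A family $(m_t)_{t\in[0,1]}$ of measures on $\D^\N$ of mass at most one is \emph{admissible} if \eqref{Lipschitz} holds for non-empty words and $m_t[I]\preceq\|\phi_{I,t}'\|^{s_0}$ for some $s_0>1$. If $P>0$ on $[0,1]$, then by \eqref{Gibbs} the Gibbs measures are admissible, and so are their restrictions to any fixed cylinder.

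\begin{lemma}\label{Jets}
If $(m_t)$ is admissible, there are $k\ge1$ and $s>1$ such that
\[
m_t[\omega\wedge\omega']\preceq|f_\omega-f_{\omega'}|_{k,t}^s\qquad(\omega\ne\omega',\ t\in[0,1]).
\]
\end{lemma}

\begin{proof}
As in \cite{Hoc}, there is $k$ such that $|f_\alpha-f_{\alpha'}|_{k,t}\ge1/k$ for all $t$ whenever $\alpha_1\ne\alpha_1'$. Otherwise compactness gives such a pair whose difference vanishes to infinite order at a point, contradicting non-degeneracy.

Now write $\omega=I\alpha$ and $\omega'=I\alpha'$, with $|I|=n$ and $\alpha_1\ne\alpha_1'$. Then $f_\omega-f_{\omega'}=\pm e^{S}(f_\alpha-f_{\alpha'})$, where $\pm e^S$ is a product of $n$ divided differences of the maps $\phi_{i,t}$. We have $e^{S(t)}\asymp\|\phi_{I,t}'\|$ and $|S^{(j)}|\preceq n$ for $j\le k$. Leibniz's rule applied to $e^{-S}(f_\omega-f_{\omega'})$ gives $|f_\omega-f_{\omega'}|_{k,t}\succeq(n+1)^{-k}\|\phi_{I,t}'\|$. Any $s\in(1,s_0)$ therefore works.
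\end{proof}

\subsection{Proof of Theorem \ref{Main}.1 (Convergence part)}
We use the covering from \cite{BF}, which is valid for every $t$. Let $|I|=n$, let $z$ be the fixed point of $\phi_{I,t}$, and suppose that $x=\phi_{I,t}(y)$ with $|x-y|<\varphi(n)$. Then $|x-z|\le\|\phi_{I,t}'\|(\varphi(n)+|x-z|)$, so $|x-z|\preceq\|\phi_{I,t}'\|\varphi(n)$. If instead $|y-\pi_t(\zeta)|<\varphi(n)$, the same bound holds with $z=\pi_t(I\zeta)$. By \eqref{Gibbs}, the resulting intervals of level $n$ have total length $\preceq e^{nP(t)}\varphi(n)$. The Borel--Cantelli lemma completes the proof. \qed

\subsection{Proof of Theorem \ref{AC} (Absolute continuity)}
Fix a smooth even function $\xi\ge0$ supported in $[-1,1]$ with integral one. Put $\xi_\delta(x)=\delta^{-1}\xi(x/\delta)$ and $\psi_\delta=\xi_\delta-\xi_{2\delta}$. The next lemma is a local form of the Littlewood--Paley argument of Peres and Schlag \cite{PeSc}.

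\begin{lemma}\label{Smoothing}
In the situation of Theorem \ref{Tangency}, let $\nu_t$ be the image of $w$ under $f\mapsto f(t)$, and let $w_*$ be the largest mass of an atom of $w$. Then
\[
\int_Q\|\nu_t*\psi_\delta\|_1\,dt\preceq\big(\delta^{c/2}+(w_*/\delta)^{1/2}\big)|Q|.
\]
\end{lemma}

\begin{proof}
Put $\ell=\delta^{2/3}$ and fix $t\in Q$ at distance at least $\ell$ from the endpoints. Discard the functions $f$ for which \eqref{few tangencies} fails at $t$, and let $e(t)$ be their mass. Let $\vartheta$ be the image of the rest of $w$ under $f\mapsto(f(t),f'(t))$. Every axis-parallel $\delta\times\delta^{1/4}$ rectangle has $\vartheta$-measure at most $M=\delta^{1+c}+w_*$. Let $\vartheta_u$ be the image of $\vartheta$ under $(x,y)\mapsto x+\ell uy$. For $|u|\le1$, Taylor's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{linearise}
\|\nu_{t+\ell u}*\psi_\delta\|_1\preceq\|\vartheta_u*\psi_\delta\|_2+e(t)+\ell^2/\delta.
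\end{equation}
Expanding the square,
\[
\int\xi(u)\|\vartheta_u*\psi_\delta\|_2^2\,du=\iint\Gamma(z-z')\,d\vartheta(z)\,d\vartheta(z'),
\]
where $\Gamma(x,y)=\int\xi(u)(\psi_\delta*\psi_\delta)(x+\ell uy)\,du$. The kernel $\Gamma$ vanishes unless $|x|\le4\delta+\ell|y|$, and $|\Gamma|\preceq1/\delta$. Since $\psi_\delta*\psi_\delta$ has integral zero, it has a uniformly bounded primitive supported in $[-4\delta,4\delta]$. Integration by parts therefore gives $|\Gamma(x,y)|\preceq\delta/(\ell y)^2$.

For $r=2^j\delta$, consider the part of the support of $\Gamma$ where $r\le\delta+\ell|y|<2r$. On it $|\Gamma|\preceq\delta/r^2$, and it is covered by $\preceq(r/\delta)(1+r\delta^{-11/12})$ of our rectangles. Only $O(\log(1/\delta))$ values of $r$ are relevant. So the double integral is
\[
\preceq M\sum_r\big(r^{-1}+\delta^{-11/12}\big)\preceq M/\delta .
\]
Now integrate \eqref{linearise} against $\xi(u)\,du\,dt$, and use $\int e\le\delta^c|Q|$. The parameters within $2\ell$ of the endpoints contribute $\preceq\ell\le\delta^{1/3}|Q|$.
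\end{proof}

Let $(m_t)$ be admissible, with $k,s$ from Lemma \ref{Jets} and $c$ from Theorem \ref{Tangency}. For each word $I$ choose a sequence $\hat I\in[I]$, and put $x_I(t)=\pi_t(\hat I)$. We measure sets of pairs $(I,t)$ by $m_t[I]\,dt$.

Let $n$ be large, let $\delta\le e^{-(\log n)^2}$, and let $Q$ be an interval with $|Q|\ge1/(2n)$. Call a set $\W$ of words of length at most $n^2$ \emph{$(n,\delta)$-regular on $Q$} if, for all $I\in\W$, $t\in Q$ and $\rho>0$,
\[
m_t(\W)\le2,\qquad m_t[I]\le n^7\delta,\qquad m_t\{J\in\W\setminus\{I\}:|x_J-x_I|_{k,t}\le\rho\}\le n^7\rho^s .
\]
Note that $n=\delta^{-o(1)}$. Divide $Q$ into intervals of length between $\delta^c$ and $2\delta^c$. By \eqref{Lipschitz}, the weights $m_t[I]$ vary on each of them by a factor $1+O(\delta^{c/2})$. On each interval we may therefore apply Theorem \ref{Tangency} and Lemma \ref{Smoothing}, with $w\{x_I\}$ equal to half the value of $m_t[I]$ at an endpoint. We find that, outside a set of $(I,t)\in\W\times Q$ of measure $\preceq\delta^c|Q|$,
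\begin{equation}\label{word tangencies}
m_t\{J\in\W\setminus\{I\}:|x_J(t)-x_I(t)|\le\delta,\ |x_J'(t)-x_I'(t)|\le\delta^{1/4}\}\preceq\delta^{1+c}.
\end{equation}
We also find that the measure $\nu_t$ which puts mass $m_t[I]$ at $x_I(t)$ for each $I\in\W$ satisfies
\begin{equation}\label{word smoothing}
\int_Q\|\nu_t*\psi_\delta\|_1\,dt\preceq\Big(\delta^{c/2}+\sup_{I\in\W,\,t\in Q}(m_t[I]/\delta)^{1/2}\Big)|Q|.
\end{equation}

\begin{proposition}\label{Density}
Let $(m_t)$ be admissible and put $\mu_t=\pi_tm_t$. Then $\mu_t$ is absolutely continuous for almost every $t$, and $\int_0^1\|\mu_t-\mu_t*\xi_\delta\|_1\,dt\preceq\delta^{c/2}$.
\end{proposition}

\begin{proof}
Let $\delta$ be small and let $n$ be least with $\lambda_2^n\le\delta^2$. Then $m_t[I]\preceq\delta^2$ for $I\in\D^n$. The words $J\in\D^n\setminus\{I\}$ with $|x_J-x_I|_{k,t}\le\rho$ all extend the shortest of their common prefixes with $I$, so by Lemma \ref{Jets} they have mass $\preceq\rho^s$. Thus $\D^n$ is $(n,\delta)$-regular on $[0,1]$. Since cylinders of level $n$ have diameter $\preceq\delta^2$, we have $\|(\mu_t-\nu_t)*\psi_\delta\|_1\preceq\delta$. So \eqref{word smoothing} gives $\int_0^1\|\mu_t*\psi_\delta\|_1\,dt\preceq\delta^{c/2}$.

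Sum this over the scales $2^{-j}\delta$. For almost every $t$ the sequence $\mu_t*\xi_{2^{-j}\delta}$ converges in $L^1$, and its limit must be $\mu_t$. The same sum gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AC}]
Suppose $\operatorname{ent}(m)>\chi:=\chi_{t_0}(m)$. Choose $s_0>1$ and $\eps>0$ with $\operatorname{ent}(m)>s_0(\chi+2\eps)$. Let $E_N$ be the set of $\omega$ such that every prefix $I$ of length at least $N$ satisfies
\[
m[I]\le e^{-s_0(\chi+2\eps)|I|},\qquad\|\phi_{I,t_0}'\|\ge e^{-(\chi+\eps)|I|}.
\]
The Shannon--McMillan--Breiman and Birkhoff theorems give $m(E_N)\to1$. Since $u_t$ is uniformly continuous in $t$, we have $\|\phi_{I,t}'\|\succeq e^{-\eps|I|}\|\phi_{I,t_0}'\|$ on an interval around $t_0$. On this interval the constant family $m|_{E_N}$ is admissible for every $N$. Apply Proposition \ref{Density} and let $N\to\infty$.
\end{proof}

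\subsection{Proof of Theorem \ref{Main}.2 (Divergence part)}
From now on $P>0$ on $[0,1]$ and $m_t$ is the Gibbs measure. Fix a word $U$, on which constants may depend, and let $\mu_t=\mu_t^U=\pi_t(m_t|_{[U]})$. We group the extensions of $U$ by their mass.

Divide $[0,1)$ into dyadic intervals of length in $(1/(2n),1/n]$, and let $t_n$ be the left endpoint of the one containing $t$. For large $n$, let $\W_n=\W_n(t)$ consist of the words $I$ that extend $U$ and are minimal with $m_{t_n}[I]\le e^{-n}$. Their cylinders partition $[U]$. By \eqref{Gibbs} and \eqref{Lipschitz},
\begin{equation}\label{cut}
|I|\asymp n\quad\text{and}\quad m_t[I]\asymp e^{-n}\qquad(I\in\W_n).
\end{equation}
For $n-6\log n\le q\le n$ put
\[
\W_{n,q}=\W_q\cup\{I\in\W_n:\hat J\notin[I]\text{ for all }J\in\W_q\}.
\]
In particular $\W_{n,n}=\W_n$. The set $\W_{n,q}$ is constant on each of the above dyadic intervals.

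\begin{lemma}\label{Regular}
For large $n$ and $e^{-q}/n\le\delta\le e^{-(\log n)^2}$, the set $\W_{n,q}$ is $(n,\delta)$-regular on each of these intervals.
\end{lemma}

\begin{proof}
Only the third condition needs proof. For distinct $I,J\in\W_{n,q}$, the word $\hat I\wedge\hat J$ is a prefix of $I$ or of $J$, so it has mass $\succeq e^{-n}$. Given $I$, let $V$ be the shortest such word among those $J\neq I$ with $|x_J-x_I|_{k,t}\le\rho$. Each of these $J$ extends $V$, apart from at most two that are prefixes of $V$. By Lemma \ref{Jets} their total mass is $\preceq m_t[V]+e^{-q}\preceq n^6m_t[V]\preceq n^6\rho^s$.
\end{proof}

The next two lemmas show that the points $x_I$ are equidistributed slightly above their mean spacing, and rarely cluster slightly below it. Let $\nu_{n,t}$ put mass $m_t[I]$ at $x_I(t)$ for each $I\in\W_n$, and let $r_n=n^4e^{-n}$.

\begin{lemma}\label{Equidistribution}
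We have $\int_0^1\|\nu_{n,t}*\xi_{r_n}-\mu_t\|_1\,dt\preceq n^{-2}$.
\end{lemma}

\begin{proof}
By \eqref{cut} there is $\eps\in(0,1)$ such that $X_{I,t}$ has diameter $\preceq e^{-2\eps n}$ for $I\in\W_n$. Choose $r=2^jr_n\asymp e^{-\eps n}$. Then $\|(\nu_{n,t}-\mu_t)*\xi_r\|_1\preceq r$, and Proposition \ref{Density} controls $\mu_t*\xi_r-\mu_t$. Finally $\xi_{r_n}-\xi_r=\sum_{0\le i<j}\psi_{2^ir_n}$. By Lemma \ref{Regular} and \eqref{word smoothing}, these terms contribute $\preceq r^{c/2}+(e^{-n}/r_n)^{1/2}\preceq n^{-2}$.
\end{proof}

Let $b_{n,q}(t)$ be the mass of those $I\in\W_n\cap\W_{n,q}$ for which some $J\in\W_q\setminus\{I\}$ satisfies $|x_J(t)-x_I(t)|\le e^{-q}/n$. Under transversality, quantities of this type were bounded by Benjamini and Solomyak \cite{BenSol} and in \cite{BakMem}.

\begin{lemma}\label{Close pairs}
For $n-6\log n\le q\le n$ we have $\int_0^1b_{n,q}(t)\,dt\preceq n^{-c/9}$.
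\end{lemma}

\begin{proof}
Put $\delta_0=e^{-q}/n$ and $\Delta=x_J-x_I$. We sort the pairs with $|\Delta(t)|\le\delta_0$ by the size of $\Delta'(t)$. For $\delta=\delta_0$ and large $n$, the bound in \eqref{word tangencies} is smaller than the mass of a single word. So outside a set of $(I,t)$ of measure $\preceq\delta_0^c$, there is no such pair with $|\Delta'(t)|\le\delta_0^{1/4}$.

Next consider the pairs with $\eta\le|\Delta'(t)|<2\eta$, where $\eta=2^j\delta_0^{1/4}\preceq1$ and $j\ge0$. Put $\delta=\eta^2/n$. Divide $[0,1)$ into dyadic intervals $Q$ with $\eta/n\preceq|Q|\le\min\{\eta,1\}/(4n)$. Fix $Q$ and $I$, and let $S$ be the set of $J$ that form such a pair with $I$ at some parameter in $Q$. Second derivatives are bounded, so for $J\in S$ and large $n$ we have
\[
\eta/2\le|\Delta'|\le3\eta\quad\text{and}\quad|\Delta|\le\delta\qquad\text{throughout }Q.
\]
In particular $|\Delta|\le\delta_0$ only on a subinterval of $Q$ of length at most $4\delta_0/\eta$. By \eqref{cut}, the proportion of $Q$ on which $I$ belongs to such a pair is
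\begin{equation}\label{proportion}
\preceq\frac{\#S\,\delta_0}{\eta|Q|}\preceq\inf_{t\in Q}\frac{m_t(S)}{n\delta}.
\end{equation}

Suppose first that $\delta\le e^{-(\log n)^2}$. Then $3\eta\le\delta^{1/4}$, so \eqref{word tangencies} gives $m_t(S)\preceq\delta^{1+c}$ outside a set of $(I,t)$ of measure $\preceq\delta^c$. Either $\{I\}\times Q$ lies in this exceptional set, or \eqref{proportion} is $\preceq\delta^c$. These values of $\eta$ therefore contribute $\preceq e^{-c(\log n)^2}$ in total.

There remain $O((\log n)^2)$ values of $\eta$. For these the cylinders are much smaller than $\delta$, so $m_t(S)\le\mu_t(B(x,2\delta))$ for every $x\in X_{I,t}$. By Markov's inequality, the set $E_t=\{x:\mu_t(B(x,2\delta))>n^{1/2}\delta\}$ has $\Leb(E_t)\le4n^{-1/2}$. With $\rho=n^{-1/4}$, Proposition \ref{Density} gives
\[
\int_0^1\mu_t(E_t)\,dt\le\int_0^1\|\mu_t-\mu_t*\xi_\rho\|_1\,dt+4n^{-1/2}\|\xi_\rho\|_\infty\preceq n^{-c/8}.
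\]
Hence $m_t(S)\le n^{1/2}\delta$ outside a set of $(I,t)$ of measure $\preceq n^{-c/8}$. Using \eqref{proportion} as before, each remaining $\eta$ contributes $\preceq n^{-c/8}+n^{-1/2}$.
\end{proof}

\begin{proposition}\label{Limsup}
For almost every $t$ the following holds. Let $g:\N\to(0,\infty)$ be non-increasing, with $g(n)\le1/(4n)$ and $\sum g(n)=\infty$. Then $\mu_t$-almost every point lies in $\bigcup_{I\in\W_n}B(x_I(t),3g(n)e^{-n})$ for infinitely many $n$.
\end{proposition}

\begin{proof}
Let $b_n$ be the sum of $b_{n,q}$ over $n-6\log n\le q\le n$. By Lemmas \ref{Equidistribution} and \ref{Close pairs}, almost every $t$ satisfies
\begin{equation}\label{good t}
\|\nu_{n,t}*\xi_{r_n}-\mu_t\|_1\to0\qquad\text{and}\qquad\sum_nb_n(t)/n<\infty.
\end{equation}
These conditions do not involve $g$. Fix such a $t$ and omit it from the notation. If the conclusion fails, then for some large $N$ the set
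\[
O=\bigcup_{q\ge N}\bigcup_{J\in\W_q}B(x_J,3g(q)e^{-q})
\]
satisfies $\mu(\R\setminus O)=3\eps>0$.

Let $d\in\N$. Call $I\in\W_n$ \emph{redundant} if $\hat J\in[I]$ for some $J\in\W_q$ with $N\le q\le n-d$. Each $J$ accounts for one $I$, so the redundant words have mass $\preceq\sum_{q\le n-d}e^{q-n}$. Choose $d$ so that this mass is at most $\eps$.

For $n\in d\N$ with $n\ge N$, call $I\in\W_n$ \emph{new} if
\[
|x_I-x_J|\ge2g(q)e^{-q}
\]
whenever $q\in d\N\cap[N,n]$, $J\in\W_q$ and $(J,q)\ne(I,n)$. The balls $B(x_I,g(n)e^{-n})$, over all such $n$ and all new $I$, are pairwise disjoint and lie in a bounded interval.

Let $n\in d\N$ be large with $g(n)\ge n^{-2}$, and suppose that $I$ fails to be new because of $(J,q)$. If $q<n-6\log n$, then $g(q)e^{-q}\ge r_n$, so $B(x_I,r_n)\subset O$. These $I$ have mass at most $(\nu_n*\xi_{r_n})(O)\le\mu(O)+\eps$. If $q\ge n-6\log n$, then $I$ is redundant or is counted by $b_n$. The new words in $\W_n$ therefore have mass at least $\eps-b_n$.

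By \eqref{cut}, the balls around their points have total length $\succeq g(n)(\eps-b_n)$. The sum of $g(n)$ over the $n$ under consideration diverges, whereas $\sum g(n)b_n$ converges by \eqref{good t}. So our disjoint balls have infinite total length, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}.2]
Take $\hat I=I^\infty$ for recurrence and $\hat I=I\zeta$ for shrinking targets. Fix $t$ such that, for every word $U$, the measure $\mu^U_t$ is absolutely continuous and Proposition \ref{Limsup} holds for both choices. Almost every $t$ qualifies. We omit $t$ from the notation and allow constants to depend on it.

Let $E\subset X$ be the set where the density of $\pi m$ is positive. Then $\Leb(X)\ge\Leb(E)>0$. We claim that every $\mu^U$-null Borel set $Z\subset X_U$ is Lebesgue null. If $V$ extends $U$, then by \eqref{Gibbs} the measure $\mu^U$ dominates a positive multiple of the image of $\pi m$ under $\phi_V$. Hence $\Leb(Z\cap\phi_V(E))=0$. Since $\Leb(\phi_V(E))\succeq\operatorname{diam}X_V$, no point of $X_U$ is a density point of $Z$. This proves the claim.

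Put $h(n)=e^{nP}\varphi(n)$, choose $L\in\N$ with $|I|\le Ln$ for $I\in\W_n$, and let $g(n)=\min\{h(Ln),1/(4n)\}$. Cauchy condensation shows that $\sum g(n)=\infty$. By Proposition \ref{Limsup} and the claim, Lebesgue almost every $x\in X_U$ lies in infinitely many balls $B(x_I,3g(n)e^{-n})$ with $I\in\W_n$.

As in \cite{BF}, we pass from balls to cylinders. For large $n$ and $I\in\W_n$, let $V$ be the shortest prefix of $\sigma^{|I|}\hat I$ with $\operatorname{diam}X_V<g(n)e^{-|I|P}$. This diameter is less than $\varphi(|I|)$. Let $\omega\in[IV]$. Then $[V]$ contains $\sigma^{|I|}\omega$. It also contains $\omega$ in the recurrence case, and $\zeta$ in the target case. So $\omega$ satisfies the required inequality at time $|I|$.

The set $X_{IV}$ contains $x_I$, and by \eqref{Gibbs} and \eqref{cut} its diameter and its measure are both $\asymp g(n)e^{-n}$. The union $G_U$ of these sets therefore has positive upper density at almost every point of $X_U$. Lebesgue's density theorem gives $\Leb(X_U\setminus G_U)=0$.

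Finally, let $x\in X$ avoid the countably many null sets $X_U\setminus G_U$. Whenever $x\in X_U$, we can extend $U$ to a word $IV$ as above with $|I|>|U|$ and $x\in X_{IV}$. Starting from the empty word and repeating, we obtain a coding of $x$ that satisfies the required inequality infinitely often.
\end{proof}

\section{Proof of Theorem \ref{Tangency}}

We first study polynomials of degree at most $K$, where $K\ge2$. A vector $A=(a_0,\ldots,a_K)$ will describe a box in which the $j$th derivative is known to precision $\delta^{a_j}$. The \emph{slopes} of $A$ are the numbers $a_j-a_{j+1}$. We call $A$ \emph{linear}, \emph{convex} or \emph{concave} if its slopes are equal, non-increasing or non-decreasing, respectively. Write $A\vee B$ and $A\wedge B$ for the coordinatewise maximum and minimum, $e_j$ for the basis vectors, $\one=(1,\ldots,1)$, and
\[
d(A,B)=\sum_j(b_j-a_j)_+ .
\]

\subsection{A lemma on submodular functions}
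Let $H:\R^{K+1}\to\R$ satisfy, for all $A$ and $B$,
\begin{align}
H(B)&\le H(A)+d(A,B),\label{H1}\\
H(A\vee B)+H(A\wedge B)&\le H(A)+H(B).\label{H2}
\end{align}
By \eqref{H1}, $H$ is Lipschitz. Write $A\tight B$ if equality holds in \eqref{H1}. This relation is closed and reflexive. It is transitive because $d$ satisfies the triangle inequality. For $1\le r\le K$ consider the following property.

\begin{itemize}
\item[$(S_r)$] Suppose the largest slope of $B$ is positive and is attained exactly at the indices $i,\ldots,i+r-1$. Then for every small $\eps>0$ there is $y\in[0,r]$ with
\[
B-\eps\sum_{j=0}^r(y-j)e_{i+j}\tight B.
\]
\end{itemize}
Thus the steepest part of $B$ can be flattened while keeping equality in \eqref{H1}. Property $(S_1)$ will come from the usual transversality argument, and it implies all the others.

\begin{lemma}\label{Submodular}
Suppose $(S_1)$ holds. Then for every linear $B$ with positive slope there is $x\in[b_K,b_0]$ with $x\one\tight B$.
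\end{lemma}

\begin{proof}
We prove $(S_r)$ by induction. Let $r\ge2$ and assume $(S_1),\ldots,(S_{r-1})$. Freeze all coordinates other than $i,\ldots,i+r$, and relabel these as $0,\ldots,r$. Let $\Omega\subset\R^{r+1}$ be the open set on which the $r$ slopes between them are positive and exceed all other slopes. Let $\Pi\subset\R^{r+1}$ be the plane of linear vectors. Put
\[
\jj=(0,1,\ldots,r),\qquad v_y=y\one-\jj,\qquad L(y)=d(0,v_y)=\sum_{j=0}^r(y-j)_+ .
\]
A \emph{subgradient} at $B\in\Pi\cap\Omega$ is a linear functional $z$ on $\Pi$ such that $H(B+C)\ge H(B)+z(C)-o(|C|)$ as $C\to0$ in $\Pi$. By \eqref{H1} it satisfies $z(C)\le d(0,C)$. Fix $\eta\in(0,1)$ and put
\[
D(z)=\min_{\eta\le y\le r-\eta}\big(L(y)-z(v_y)\big).
\]
Let $M<\infty$ be the least non-negative upper bound for $D(z)$, over all subgradients at all points of $\Pi\cap\Omega$. Our aim is to show that $M$ is small.

\smallskip
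\emph{Step 1: straightening.} Let $B\in\Pi\cap\Omega$ have slope $\tau$, and let $\eps$ be small. Let $C$ be convex or concave, with slopes in $[\tau-\eps,\tau]$ and $|C-B|_\infty\le r\eps$. We claim that there is $C^*\in\Pi$ with
\begin{equation}\label{straight}
C^*\tight C,\qquad c_0^*-c_r^*\le c_0-c_r,\qquad|C^*-C|_\infty\le r\eps.
\end{equation}
Suppose $C$ is convex, and write $\tau(A)$ for the largest slope of $A$. Consider the convex $A\tight C$ with slopes in $[\tau-\eps,\tau]$ such that $a_0-a_r\le c_0-c_r$ and $|A-C|_\infty\le r(\tau-\tau(A))$. They form a compact subset of $\Omega$ containing $C$. Choose one that minimises $\tau(A)$.

If $A$ is not linear, its largest slope is attained exactly at the first $r'$ indices, for some $r'<r$. Apply $(S_{r'})$ with a very small $\eps'$. The first $r'$ slopes fall by $\eps'$, the next one rises by an amount in $[0,r\eps']$, and the later ones are unchanged. No coordinate moves by more than $r\eps'$, and $a_0-a_r$ does not increase. The new vector is still in our compact set, which contradicts minimality. The concave case is the same, using the last $r'$ slopes.

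\smallskip
\emph{Step 2: a comparison principle.} Let $B\in\Pi$ and $\eps>0$, and suppose that $B-uv_y\in\Omega$ for all $u\in[0,\eps]$ and $y\in[0,r]$. We claim that some $y\in[\eta,r-\eta]$ satisfies
\begin{equation}\label{Hopf}
H(B-\eps v_y)+\eps L(y)\le H(B)+M\eps.
\end{equation}
The Moreau envelope $L_N(y)=\min_{\eta\le y'\le r-\eta}(L(y')+N(y-y')^2)$ is convex and $C^1$, and $L_N\le L$ on $[\eta,r-\eta]$. Put
\[
\Psi(u,y)=H(B-uv_y)+uL_N(y)-Mu.
\]
Since $H$ is Lipschitz and $L_N(0),L_N(r)\ge N\eta^2$, for large $N$ none of the functions $\Psi(u,\cdot)$ with $u>0$ has its minimum on $[0,r]$ at an endpoint.

Suppose that $\min_y\Psi(\eps,y)>H(B)$. Since $\Psi(0,y)=H(B)$, for small $\rho>0$ the function $\Psi+\rho/u$ attains its minimum on $(0,\eps]\times[0,r]$ at an interior point $(u,y)$. The variables $(uy,u)$ are affine coordinates on $\Pi$, and $\Theta=uL_N(y)-Mu+\rho/u$ is $C^1$ in them. Differentiating $\Theta$ gives a subgradient $z$ at $B-uv_y$ with
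\[
z(v_{y'})=L_N(y)+(y'-y)L_N'(y)-M-\rho/u^2\le L(y')-M-\rho/u^2
\]
for $y'\in[\eta,r-\eta]$. Then $D(z)>M$, which is impossible. So $\min_y\Psi(\eps,y)\le H(B)$. Letting $N\to\infty$ and taking a limit point of the minimisers proves \eqref{Hopf}.

\smallskip
\emph{Step 3: we have $M\le(r+2)\eta$.} Suppose not. Put $\theta=\eta/L(r)$ and $\kappa=\theta\eta/(r(r+1))$. Choose a subgradient $z$ at a point $B$ with
\[
D(z)>\max\{(r+2)\eta,\ M-\kappa\eta/2\}.
\]
We first extend $z$ to $\R^{r+1}$. Write $S=z(\one)$ and $W=z(\jj)$. The inequality $z\le d(0,\cdot)$ gives $0\le S\le r+1$, $W\le rS$ and $W\le L(r)=r(r+1)/2$. The function $L(y)-z(v_y)=L(y)-Sy+W$ is $(r+1)$-Lipschitz, so it is at least $\eta$ on all of $[0,r]$. Taking $y=0$ and $y=r$ gives $\eta/r\le S\le r+1-\eta/r$.

Let $g_j=\min\{1,(S-j)_+\}$. Then $g\cdot\one=S$, and $g\cdot v_y=L(y)$ for $y=\lfloor S\rfloor$. It follows that $g\cdot\jj\le W-\eta$. The vector $p=(1-\theta)g+\theta S\one/(r+1)$ therefore satisfies
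\[
\kappa\le p_j\le1-\kappa,\qquad p\cdot\one=S,\qquad p\cdot\jj\le W.
\]
So $z$ is the restriction to $\Pi$ of
\[
z(C)=p\cdot C-\beta(c_0-c_r),\qquad\text{where }\beta=(W-p\cdot\jj)/r\ge0.
\]
The function $G(C)=H(C)-H(B)-z(C-B)$ satisfies \eqref{H2}, and $G(B)=0$.

For small $\eps$, take $y$ from \eqref{Hopf} and put $A=B-\eps v_y$. Then
\begin{equation}\label{upper}
G(A)\le(M-D(z))\eps\le\kappa\eta\eps/2.
\end{equation}
Let $C$ be the convex vector $A\vee B$ or the concave vector $A\wedge B$, and take $C^*$ from Step 1. The functional $c_0-c_1-c_{r-1}+c_r$ vanishes on $\Pi$, and at $C$ it has absolute value $\eps\min\{1,y,r-y\}\ge\eta\eps$. Hence $|C-C^*|_1\ge\eta\eps/2$. By \eqref{straight} and $\beta\ge0$,
\[
G(C)-G(C^*)\ge d(C^*,C)-p\cdot(C-C^*)\ge\kappa|C-C^*|_1\ge\kappa\eta\eps/2.
\]
Also $G(C^*)\ge-o(\eps)$, because $C^*\in\Pi$ and $z$ is a subgradient. Now \eqref{H2} gives
\[
G(A)\ge G(A\vee B)+G(A\wedge B)\ge\kappa\eta\eps-o(\eps),
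\]
which contradicts \eqref{upper}.

\smallskip
Letting $\eta\to0$ in \eqref{Hopf}, we obtain $y\in[0,r]$ with $B-\eps v_y\tight B$. This proves $(S_r)$. When $r=K$, Step 2 allows every $\eps$ smaller than the slope $\tau$ of $B$. Letting $\eps\to\tau$ proves the lemma.
\end{proof}

\subsection{Polynomials}
Let $m$ be a finitely supported probability measure on the polynomials of degree at most $K$ with coefficients bounded by $1/\delta$. Let $(f,t)$ be distributed according to $m\times\Leb|_{[0,1]}$, and put
\[
\mathcal B_A=\mathcal B_A(f,t)=\{g:|g^{(j)}(t)-f^{(j)}(t)|\le\delta^{a_j}\text{ for }0\le j\le K\},\qquad N_A=m(\mathcal B_A).
\]
We write $Z\lessapprox Z'$ if for every $\eps>0$ there is $c'>0$ with the following property: for all $\delta<c'$ and all $m$, we have $Z\le\delta^{-\eps}Z'$ with probability at least $1-\delta^{c'}$. This relation is transitive and respects finite sums and products. By Markov's inequality it holds whenever $\mathbb E(Z/Z')\preceq1$.

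\begin{lemma}\label{Typical}
Fix $A,B\in\R^{K+1}$.
\begin{enumerate}
\item $\delta^{d(A,B)}N_A\lessapprox N_B$.
\item $N_AN_B\lessapprox N_{A\vee B}N_{A\wedge B}$.
\item Fix $0\le j<K$ and $v\in\R$, and suppose all slopes of $A$ are at most $\tau$, where $\tau\ge0$. Let $Z$ be the mass of those $g\in\mathcal B_A$ for which $\Delta=g-f$ satisfies
\[
\Delta^{(j+1)}(t)\ne0\quad\text{and}\quad|\Delta^{(j)}(t)|\le\delta^{\tau+v}|\Delta^{(j+1)}(t)|.
\]
Then $Z\lessapprox\delta^vN_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t$ and identify $g$ with $(g(t),\ldots,g^{(K)}(t))$. An \emph{$A$-cell} is a product of dyadic intervals with lengths in $(\delta^{a_j}/2,\delta^{a_j}]$. Let $M_A$ be the mass of the $A$-cell containing $f$, and let $N_A^*$ be the mass of $\mathcal B_A$ enlarged by a factor $3$. Then $M_A\le N_A\le N_A^*$.

The integral of $1/M_B$ over a $B$-cell is at most one, and an enlarged $A$-box meets $\preceq\delta^{-d(A,B)}$ such cells. Fubini's theorem gives $\mathbb E(N_A^*/M_B)\preceq\delta^{-d(A,B)}$. This proves (1), and shows that $N_A^*\lessapprox M_A$.

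Each $(A\vee B)$-cell is the intersection of an $A$-cell $S_1$ and a $B$-cell $S_2$ that lie in a common $(A\wedge B)$-cell $S$. Therefore
\[
\mathbb E\frac{M_AM_B}{M_{A\vee B}M_{A\wedge B}}\le\sum_{S:\,m(S)>0}\ \sum_{S_1,S_2\subset S}\frac{m(S_1)m(S_2)}{m(S)}=1,
\]
and (2) follows.

For (3), fix $f$ and divide $[0,1]$ into intervals $Q$ with $\delta^\tau/2\le|Q|\le\delta^\tau$. Let $S_Q=\bigcup_{t\in Q}\mathcal B_A(f,t)$. Taylor's formula and the bound on the slopes give $m(S_Q)\le N_A^*(f,t)$ for every $t\in Q$. If $g$ is counted by $Z$ at $t$, then the formula for the logarithmic derivative shows that $t$ is within $K\delta^{\tau+v}$ of a complex root of the non-constant polynomial $\Delta^{(j)}$. Thus $\int_QZ\,dt\preceq\delta^v|Q|\,m(S_Q)$, and so $\mathbb E(Z/N_A^*)\preceq\delta^v$.
\end{proof}

\begin{proposition}\label{Boxes}
If $B$ is linear with positive slope, then
\[
N_B\lessapprox\sup_{b_K\le x\le b_0}\delta^{d(x\one,B)}N_{x\one}.
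\]
\end{proposition}

\begin{proof}
We first derive an approximate form of $(S_1)$. Let $C\in\R^{K+1}$, $0\le j<K$, $\eps>0$ and $q\in\N$. Put $A_u=C-(\eps-u)e_j+ue_{j+1}$ and $\tau=c_j-c_{j+1}-\eps$. Suppose that $\tau\ge0$ and that all slopes of $A_u$ are at most $\tau$ for $u\in[0,\eps]$. If $g\in\mathcal B_C\setminus\mathcal B_{A_\eps}$, there is a multiple $u\in[0,\eps)$ of $\eps/q$ with
\[
\delta^{c_{j+1}+u+\eps/q}<|(g-f)^{(j+1)}(t)|\le\delta^{c_{j+1}+u}.
\]
Such a $g$ is counted in Lemma \ref{Typical}(3), with $A=A_u$ and $v=\eps-u-\eps/q$. Since $d(A_u,C)=\eps-u$, we obtain
\begin{equation}\label{Marstrand}
N_C\lessapprox\delta^{-\eps/q}\sum_{u\in\{0,\eps/q,\ldots,\eps\}}\delta^{d(A_u,C)}N_{A_u}.
\end{equation}

Suppose the proposition is false. Then there are $\eps_0>0$, scales $\delta_n\to0$ and measures $m_n$ for which its left side exceeds $\delta_n^{-\eps_0}$ times its right side with probability greater than $\delta_n^{1/n}$.

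Consider the countably many instances of Lemma \ref{Typical}(1), Lemma \ref{Typical}(2) and \eqref{Marstrand} with rational data, each with a loss $\delta^{-1/l}$ for some $l\in\N$. For any finite collection of them, the probability of a failure is less than $\delta_n^{1/n}$ once $n$ is large. We can therefore choose $(f_n,t_n)$ in the above events so that each instance holds for all large $n$. Put
\[
H_n(A)=\frac{\log N_A(f_n,t_n)}{\log\delta_n}.
\]
These functions are non-negative and non-decreasing in each coordinate, and $H_n(-2\one)=0$ for large $n$. By Lemma \ref{Typical}(1), a subsequence converges at all rational points to a function that satisfies \eqref{H1}. Let $H$ be its continuous extension. By monotonicity the subsequence converges to $H$ everywhere.

Lemma \ref{Typical}(2) gives \eqref{H2}. Letting $q\to\infty$ in the limiting form of \eqref{Marstrand} gives $A_u\tight C$ for some $u\in[0,\eps]$. If the $j$th slope of a vector is positive and strictly the largest, and $\eps$ is small, then the hypotheses of \eqref{Marstrand} hold for all nearby rational data. So $(S_1)$ follows by continuity.

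On the other hand, our choice of $(f_n,t_n)$ gives $H(B)\le H(x\one)+d(x\one,B)-\eps_0$ for all $x\in[b_K,b_0]$. This contradicts Lemma \ref{Submodular}.
\end{proof}

\subsection{Smooth functions}

\begin{proof}[Proof of Theorem \ref{Tangency}]
We may assume $s\le2$. Put
\[
\theta=\frac{s-1}{100},\qquad a=1-\theta,\qquad K=\Big\lceil\frac{2k}{\theta}\Big\rceil,\qquad\theta'=\frac{\theta}{4K},
\]
and let $0<c<\theta'/4$. Divide $Q$ into intervals of a common length $\ell\in[\delta^{\theta/k}/2,\delta^{\theta/k}]$. It suffices to treat one of them, say $[t_0,t_0+\ell]$. Write $t=t_0+\ell u$, and let $p_f$ be the Taylor polynomial of degree $K$ at $0$ of $u\mapsto f(t_0+\ell u)$. For small $\delta$,
\begin{equation}\label{Taylor}
|p_f^{(j)}(u)-\ell^jf^{(j)}(t)|\le\delta^2\qquad(0\le j\le K,\ 0\le u\le1).
\end{equation}
We apply Lemma \ref{Typical} and Proposition \ref{Boxes} to the image of $w$ under $f\mapsto p_f$. Their inequalities are homogeneous, so they remain valid for measures of mass at most one.

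If $x\le1$ and $p_g\in\mathcal B_{x\one}(p_f,u)$, then \eqref{Taylor} gives $|g-f|_{k,t}\preceq\delta^{x-\theta}$. By hypothesis,
\begin{equation}\label{balls}
w\{g\ne f:p_g\in\mathcal B_{x\one}\}\preceq\delta^{sx-2\theta-c},\qquad N_{x\one}\preceq\delta^{1-c}+\delta^{sx-2\theta-c}.
\end{equation}
Let $B_\tau=(a-j\tau)_{j=0}^K$, where $0<\tau\le a-1/5$. For every $x$,
\[
sx+d(x\one,B_\tau)\ge sx+(a-x)+(s-1)(a-\tau-x)\ge a+\frac{s-1}{5}\ge1+2\theta.
\]
So Proposition \ref{Boxes} gives
\begin{equation}\label{linear boxes}
N_{B_\tau}\lessapprox\delta^{1-c}.
\end{equation}

Now let $g$ belong to the set in \eqref{few tangencies}. Write $|p_g^{(j)}(u)-p_f^{(j)}(u)|=\delta^{b_j}$, allowing $b_j=\infty$. For small $\delta$, \eqref{Taylor} gives $b_0\ge a+\theta/2$, $b_1\ge1/4$, and $b_j\ge0$ for all $j$. By \eqref{balls}, those $g$ with every $b_j\ge a$ have mass $\preceq\delta^{sa-2\theta-c}\le\delta^{1+\theta}$.

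For any other $g$, put $\tau_0=\max_{j\ge1}(a-b_j)/j$. Then $0<\tau_0\le a-1/4$. If the maximum is attained at $j_0$, then $b_0-b_{j_0}\ge j_0\tau_0+\theta/2$. Hence some $j<j_0$ has $b_{j+1}<\infty$ and $b_j-b_{j+1}\ge\tau_0+2\theta'$. Round $\tau_0$ up to a multiple $\tau$ of $\theta'$. Then $\tau\le a-1/5$, $p_g\in\mathcal B_{B_\tau}$, and $b_j-b_{j+1}\ge\tau+\theta'$.

There are boundedly many pairs $(\tau,j)$. By Lemma \ref{Typical}(3) and \eqref{linear boxes}, these $g$ have total mass $\lessapprox\delta^{1+\theta'-c}$. So the left side of \eqref{few tangencies} is $\preceq\delta^{1+\theta'/2-c}$ outside a set of $(f,u)$ of measure $\preceq\delta^{c'}$, where $c'>0$ depends only on $k$ and $s$. Choosing $c<\min\{c',\theta'/4\}$ completes the proof.
\end{proof}

\end{document}
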